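\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\om}{\omega}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ev}{\mathrm{ev}}
\numberwithin{equation}{section}

\begin{document}
\title[The homology classes of displaceable Lagrangians]{On the homology classes of\\ displaceable Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
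We determine which integral homology classes of a symplectic manifold contain a displaceable Lagrangian submanifold. In dimension at least six these are exactly the classes of oriented Lagrangian immersions which have self-intersection zero. In closed four-manifolds only the zero class occurs. The reason for the first statement is that every closed Lagrangian submanifold of even Euler characteristic becomes displaceable after a modification inside an arbitrarily small ball. Such modifications reduce Lagrangian intersections to the number required by homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Does the position of a Lagrangian submanifold in the homology of the ambient manifold prevent its displacement? The self-intersection number is an evident obstruction, and Floer theory provides further ones. Albers \cite{Al} showed that a displaceable monotone Lagrangian submanifold of minimal Maslov number at least two is null-homologous modulo two. Entov and Polterovich \cite{EP} turned his argument into a criterion for heaviness. Without monotonicity, Fukaya, Oh, Ohta and Ono \cite{FOOO} proved that a relatively spin Lagrangian submanifold is non-displaceable if its whole rational homology injects into that of the ambient manifold.

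These results suggest that a non-zero fundamental class alone might obstruct displacement. We show that it does not, and we determine all classes which occur. The first basic theorem, theorem \ref{thm:self}, contains the following statement.

\begin{Thm*}
Let $L$ be a closed connected Lagrangian submanifold of a symplectic manifold of dimension $2n\geq4$, and let $B$ be a neighborhood of a point of $L$. If $\chi(L)$ is even, there are Lagrangian submanifolds of arbitrarily small displacement energy which coincide with $L$ outside $B$. If $L$ is oriented, $\chi(L)=0$ and $n\geq3$, they can be chosen oriented.
\end{Thm*}

This applies for instance to the anti-diagonal in $\CP^k\times\CP^k$ for odd $k$, to a linear Lagrangian torus in $T^{2n}$, and to the zero section in the cotangent bundle of any closed connected odd-dimensional manifold of dimension at least three. The modification does not change the image of the homology of $L$ in that of the ambient manifold. Together with an extension of Albers' vanishing result (theorem \ref{thm:rigid}) we obtain a classification.

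\begin{Cor*}
Let $(M^{2n},\om)$ be a connected symplectic manifold and $A\in\HH_n(M;\Z)$.
\begin{enumerate}
\item For $n\geq3$, the class $A$ contains a displaceable closed oriented Lagrangian submanifold if and only if $A\cdot A=0$ and $A$ is represented by a Lagrangian immersion of a closed oriented manifold.
\item If $M$ is simply connected and $n=3$, every class $A$ contains one.
\item If $M$ is closed and $n=2$, only $A=0$ does.
\end{enumerate}
\end{Cor*}

Modulo two there is no exception in dimension four: a class contains a displaceable Lagrangian surface exactly if its square vanishes. The second basic theorem, theorem \ref{thm:pair}, is the analogue of the first for the intersections of $L$ with another submanifold. We also disprove the width inequality of Barraud and Cornea in every symplectic manifold of dimension at least four.

The closest earlier results known to us are of two kinds. Laudenbach and Sikorav \cite{LS} and Polterovich \cite{Po2} displaced submanifolds of middle dimension which are \emph{not} Lagrangian. Eliashberg and Murphy \cite{EM} and Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} discovered flexible embedded Lagrangian submanifolds in dimension at least six, and Dimitroglou Rizell \cite{DR} observed that their examples have infinite width. We are not aware of an earlier example of a displaceable Lagrangian submanifold with non-zero homology class.

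Our constructions are more elementary than those of \cite{EM,EEMS}. They combine the Gromov--Lees theorem with Lagrangian surgery and the usual tubing of differential topology. Two points need care. A submanifold and its Hamiltonian image have to be modified simultaneously. Moreover, for even $n$ half of the double points admit no orientable Polterovich surgery, and we resolve these by passing to clean intersections.

\medskip
\noindent\textit{Organization of the paper.}\quad
Section \ref{sec:prelim} collects the facts on Lagrangian immersions and surgery that we use. The three basic theorems are formulated in section \ref{sec:basic}, and section \ref{sec:proofs} contains their proofs. The applications in section \ref{sec:appl} concern first the extrinsic topology and then Lagrangian intersections.

\section{Lagrangian immersions and Lagrangian surgery}\label{sec:prelim}

Throughout, $(M,\om)$ is a connected symplectic manifold of dimension $2n\geq4$ without boundary. It need not be closed. Lagrangian submanifolds are closed and embedded, and Hamiltonian functions have compact support. We write
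\[
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt .
\]
The \emph{displacement energy} $e(L)$ is the infimum of $\|H\|$ over all $H$ whose time-one map displaces $L$. The normal bundle of a Lagrangian submanifold is $T^*L$. Hence
\begin{equation}\label{eq:euler}
[L]\cdot[L]\equiv\chi(L)\pmod 2,\qquad\text{and}\qquad [L]\cdot[L]=\pm\chi(L)\ \text{ if $L$ is oriented.}
\end{equation}

\begin{Def}
Let $B\subset M$ be open. A Lagrangian submanifold $L'$ is a \emph{modification of $L$ in $B$} if $L'$ and $L$ coincide outside a compact subset of $B$. If $L$ is oriented, the modification is called \emph{oriented} if $L'$ carries an orientation which agrees with that of $L$ outside this compact set.
\end{Def}

\noindent\textbf{The $h$-principle.}\quad
We use the Gromov--Lees theorem in its relative form, see \cite{Gr2,Le} and \cite[chapter 16]{EMi}.

\begin{Thm}[Gromov, Lees]\label{thm:GL}
Let $(V^{2n},\om)$ be a symplectic manifold and $N^n$ a compact manifold, possibly with boundary. Let $g:N\to V$ be a smooth map which is a Lagrangian immersion near $\partial N$. Assume that
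\begin{enumerate}
\item[(i)] $[g^*\om]=0\in\HH^2(N,\partial N;\R)$,
\item[(ii)] the isomorphism $TN\otimes\C\to g^*TV$ defined by $dg$ near $\partial N$ extends to an isomorphism of complex vector bundles over $N$.
\end{enumerate}
Then $g$ is homotopic, relative to a neighborhood of $\partial N$, to a Lagrangian immersion.
\end{Thm}

After a small perturbation, the only multiple points of a Lagrangian immersion are transverse double points.

\medskip
\noindent\textbf{Surgery along clean intersections.}\quad
The following construction is due to Lalonde--Sikorav and Polterovich \cite{Po1} for transverse intersections. For clean intersections see Mak--Wu \cite{MW}.

Let two Lagrangian sheets $Q_0,Q_1$ intersect cleanly along a closed connected submanifold $C$ of codimension $m\geq2$ in each of them. By Po\'zniak's normal form \cite{Pz}, a neighborhood of $C$ is identified with a neighborhood of $C$ in $T^*Q_0$ so that $Q_1$ becomes the conormal bundle of $C$. Choose a metric on $Q_0$. Let $\nu$ be the normal bundle of $C$ in $Q_0$, and let $c_v$ be the geodesic with initial vector $v$.

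Take an embedded curve $(a(s),b(s))$ in $[0,\infty)^2\setminus\{0\}$ which comes in along the $a$-axis, turns near the origin and leaves along the $b$-axis. For $\sigma=\pm1$ consider the map
\begin{equation}\label{eq:neck}
(v,s)\longmapsto\Big(c_v\big(a(s)\big),\ \sigma\, b(s)\,\dot c_v\big(a(s)\big)^\flat\Big),\qquad v\in\nu,\ |v|=1 .
\end{equation}
By the Gauss lemma it pulls the canonical one-form back to $\sigma b\,da$. It is therefore a Lagrangian embedding, and its ends lie in $Q_0$ and $Q_1$. \emph{Surgery along $C$} replaces $Q_0\cup Q_1$ near $C$ by this neck. As $m\geq2$, the surgery disconnects neither sheet, and it connects the two sheets to each other.

\begin{Lemma}\label{lem:orient}
Let $g$ be a Morse--Bott function on $\R^n$. Let $Q_0$ be the zero section of $T^*\R^n$ and $Q_1$ the graph of $dg$, and orient both. Put $\varepsilon=1$ if the projection $Q_1\to Q_0$ preserves the orientations, and $\varepsilon=-1$ otherwise. Let $C$ be a compact critical manifold of codimension $m\geq2$ and index $\lambda$. If $m$ is odd, or if $\varepsilon(-1)^\lambda=-1$, then the surgery along $C$ can be made compatible with the orientations.
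\end{Lemma}

\begin{proof}
In \eqref{eq:neck} the direction of increasing $s$ points towards $C$ on $Q_0$ and away from $C$ on $Q_1$. So the neck is compatible with the orientations if and only if
\[
\mathrm{id}\oplus\sigma\flat:\ TC\oplus\nu\longrightarrow TC\oplus\nu^*
\]
is orientation reversing as a map $TQ_0\to TQ_1$. Here $TQ_1/TC$ is identified with $\nu^*$ by the symplectic form. Under this identification the inverse of the projection induces the Hessian $\nu\to\nu^*$ of $g$. Thus the sign of the displayed map is $\sigma^m\varepsilon(-1)^\lambda$. Under either hypothesis we can choose $\sigma$ so that this sign is $-1$.
\end{proof}

\section{Basic theorems}\label{sec:basic}

The first two theorems are the flexible part of the paper.

\begin{Thm}\label{thm:self}
Let $L\subset M$ be a connected Lagrangian submanifold, $B$ an open neighborhood of a point of $L$, and $\epsilon>0$.
\begin{enumerate}
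\item There are a connected modification $L'$ of $L$ in $B$ and a Hamiltonian diffeomorphism $\phi$ of Hofer norm less than $\epsilon$ with the following property. If $\chi(L)$ is even, $L'$ and $\phi(L')$ are disjoint. If $\chi(L)$ is odd, they intersect transversely in one point.
\item If $L$ is oriented and $n\geq3$, there are a connected oriented modification $L'$ of $L$ in $B$ and such a $\phi$ for which $L'$ and $\phi(L')$ intersect transversely in exactly $|\chi(L)|$ points.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:pair}
Let $n\geq3$, and let $L\subset M$ be a connected Lagrangian submanifold for which $\pi_1(L)\to\pi_1(M)$ is onto. Let $K\subset M$ be any closed connected submanifold of dimension $n$, and let $B$ be an open neighborhood of a point of $L$.
\begin{enumerate}
\item There are a connected modification $L'$ of $L$ in $B$ and a Hamiltonian diffeomorphism $\phi$ such that $\phi(L')$ is transverse to $K$ and meets it in at most one point.
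\item If $L$ and $K$ are oriented, there are a connected oriented modification $L'$ of $L$ in $B$ and a Hamiltonian diffeomorphism $\phi$ such that $\phi(L')$ meets $K$ transversely in exactly $|[L]\cdot[K]|$ points.
\end{enumerate}
\end{Thm}

\begin{Rmk}\label{rmk:degree}
We may shrink $B$ and assume from now on that
\[
B=D\times\{|p|<\delta\}
\]
in a Weinstein neighborhood of $L$, where $D\subset L$ is a small open disk. The projection $B\to D$, extended by the identity, then defines a map $r:L'\to L$. It has degree one modulo two, and degree one for oriented modifications. The inclusion of $L'$ into $M$ is homotopic to $r$ followed by the inclusion of $L$.

A map of degree one is onto in homology. Hence $[L']=[L]$, and $\HH_k(L')$ and $\HH_k(L)$ have the same image in $\HH_k(M)$ for all $k$. The coefficients here are $\Z/2$ in general and $\Z$ for oriented modifications. In particular, the numbers of intersection points in theorems \ref{thm:self} and \ref{thm:pair} are the smallest ones allowed by homology.
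\end{Rmk}

The third theorem is the rigid counterpart. It shows that Albers' vanishing theorem for the fundamental class can only fail in the presence of holomorphic curves of small index. We denote the Maslov index by $\mu$.

\begin{Thm}\label{thm:rigid}
Let $M$ be closed, and let the Lagrangian submanifold $L$ be displaced by the time-one map of $H$. Assume that there is a compatible almost complex structure $J$ with the following property. Every non-constant $J$-holomorphic disk with boundary on $L$ and area at most $\|H\|$ has $\mu\geq2$, and every non-constant $J$-holomorphic sphere of area at most $\|H\|$ has $c_1\geq1$.

Then $[L]=0\in\HH_n(M;\Z/2)$. If $L$ is oriented and spin, then $[L]=0\in\HH_n(M;\Z)$.
\end{Thm}

\section{Proof of the basic theorems}\label{sec:proofs}

\subsection{Orientable resolution of double points}
For odd $n$ every transverse double point admits an orientable surgery. For even $n$ this holds only for double points of one sign. We exchange a double point of the other sign for clean intersections which can all be resolved orientably. The idea is that a surface of genus two has negative Euler characteristic, whereas circles impose no condition. The circles come from round handles in the sense of Asimov \cite{As}.

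\begin{Lemma}\label{lem:MB}
For $n\geq4$ there is a Morse--Bott function $g$ on $\R^n$ which equals $|q|^2$ outside a compact set and whose critical manifolds are finitely many circles, one surface of index $1$ and one point of index $3$.
\end{Lemma}

\begin{proof}
We first construct such a function $h$ on $\R^3$.

A handlebody of genus two consists of two solid tori joined by a one-handle $D^2\times[-1,1]$. Let $Y$ be obtained from it by removing the open ball $\{|z|<\frac12\}\times(-1,1)$. The closure of this ball lies in the interior of the handlebody. The manifold $Y$ consists of the two solid tori and the round handle $S^1\times[\frac12,1]\times[-1,1]$, attached along $S^1\times[\frac12,1]\times\{\pm1\}$. Hence $Y$ carries a Morse--Bott function which is constant, maximal and regular on $\partial Y$ and whose critical set consists of three circles. Two of them are the cores of the solid tori, and the third is the core of the round handle.

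Now split $S^3$ along a surface $\Sigma$ into two handlebodies of genus two. Write each of them as the union of a copy of $Y$ and a ball. Use the function just described on both copies of $Y$, and modify it near $\Sigma$ so that it becomes smooth with a non-degenerate local maximum along $\Sigma$. Extend it over the first ball with a single non-degenerate maximum. Remove the center of the second ball, and let the function increase radially to infinity on the rest of that ball.

By the disk theorem we may identify the complement of this center with $\R^3$ so that the result $h$ equals $|x|^2$ outside a compact set. We compose $h$ with an increasing diffeomorphism of $\R$ which is the identity for large values and lowers the remaining values sufficiently. In this way we arrange $h\leq|x|^2$ everywhere. The critical set of $h$ consists of six circles, the surface $\Sigma$ of index $1$, and a point of index $3$.

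Write $q=(x,y)\in\R^3\times\R^{n-3}$. Let $\rho:[0,\infty)\to[0,1]$ be non-increasing, compactly supported and equal to $1$ near $0$. Put
\[
g(x,y)=|x|^2+|y|^2+\rho(|y|)\big(h(x)-|x|^2\big).
\]
The derivative of $g$ with respect to $|y|$ is positive for $y\neq0$. Near $y=0$ we have $g=h(x)+|y|^2$. So $g$ has the same critical manifolds as $h$, with the same indices.
\end{proof}

\begin{Prop}\label{prop:resolve}
Let $f:N\to M$ be a Lagrangian immersion of a closed manifold whose only multiple points are transverse double points. There is a Lagrangian submanifold $L$ which coincides with $f(N)$ outside arbitrarily small balls around the double points. It is connected if $f(N)$ is, and $[L]=f_*[N]$ modulo two.

If $N$ is oriented and $n\geq3$, then $L$ can be chosen with an orientation that agrees with that of $N$ outside these balls. In this case $[L]=f_*[N]\in\HH_n(M;\Z)$.
\end{Prop}

\begin{proof}
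Near a double point choose Darboux coordinates in which the two sheets are the zero section and the graph of $d|q|^2$. Surgery at the origin removes the double point. In the oriented case, lemma \ref{lem:orient} shows that it can be made compatible with the orientations unless $n$ is even and $\varepsilon=1$.

In that case $n\geq4$. We replace $|q|^2$ by $\eta^2g(q/\eta)$, where $g$ is the function of lemma \ref{lem:MB} and $\eta>0$ is small. The two sheets now intersect cleanly along the critical manifolds. The circles have odd codimension $n-1$. The surface and the point have odd index, so that $\varepsilon(-1)^\lambda=-1$ for them. All codimensions are at least two. By lemma \ref{lem:orient} we can perform an orientation compatible surgery along every critical manifold.

All changes take place in balls, so they do not affect the homology class. Every surgery joins the two sheets and disconnects neither of them.
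\end{proof}

\subsection{Removing a pair of intersection points}

\begin{Prop}\label{prop:tube}
Let $L\subset M$ be a connected Lagrangian submanifold and $K\subset M$ a closed $n$-dimensional submanifold. Let $\gamma\subset K$ be an embedded arc which meets $L$ exactly in its endpoints $x,y$, and assume that $L$ and $K$ are transverse at these points. For every open neighborhood $U$ of $\gamma$ there is a connected modification $L'$ of $L$ in $U$ with
\[
L'\cap K=(L\cap K)\setminus\{x,y\},
\]
and $L'=L$ near these remaining points. If $n\geq3$, if $L$ and $K$ are oriented, and if $x$ and $y$ have opposite signs, then the modification can be chosen oriented.
\end{Prop}

\begin{proof}
Shrinking $U$, we find a diffeomorphism $U\cong\R\times\R^{n-1}\times\R^n$ under which
\[
K\cap U=\R\times\R^{n-1}\times0,\qquad \gamma=[-1,1]\times0\times0,\qquad L\cap U=\{\pm1\}\times0\times\R^n .
\]
Put $V=U\setminus K$. Let $\Delta=\{\pm1\}\times0\times\{|w|\leq2\}$, which is a pair of disks in $L$. Let $N\subset V$ be obtained by smoothing the corners of
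\[
\big([-1,1]\times0\times\{|w|=1\}\big)\ \cup\ \big(\{\pm1\}\times0\times\{1\leq|w|\leq2\}\big).
\]
Then $N\cong S^{n-1}\times[0,1]$, we have $\partial N=\partial\Delta$, and $N$ coincides with $L$ near $\partial N$. We verify the hypotheses of theorem \ref{thm:GL} for the inclusion $N\to V$.

\smallskip
(i) For $n\geq3$ we have $\HH^2(N,\partial N;\R)=0$. For $n=2$ the class of $\om$ is determined by $\int_N\om$. The union of $N$ and $\Delta$ along their boundary is a sphere mapped into the contractible set $U$, and $\Delta$ is Lagrangian. Hence this integral vanishes.

\smallskip
(ii) Let $W$ be obtained from $\Delta\times[0,1]$ by attaching the one-handle $[-1,1]\times\{|w|\leq1\}$ to $\Delta\times\{1\}$. This is a cobordism from $\Delta$ to $N$ which is a product along $\partial\Delta$. It comes with an evident map $j:W\to U$. Since $\Delta$ is Lagrangian, we have an isomorphism
\[
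TW\otimes\C\cong j^*TM\oplus\C
\]
over $\Delta\times[0,1]$. Up to homotopy $W$ is obtained from this set by attaching a single one-cell, and $U(n+1)$ is connected. So the isomorphism extends over $W$.

Restricting it to $N$ we obtain an isomorphism $(TN\otimes\C)\oplus\C\cong TM|_N\oplus\C$. Near $\partial N$ it is the stabilization of the given one. The pair $(U(n+1),U(n))$ is $2n$-connected and $\dim N=n$. We may therefore remove the trivial summand relative to a neighborhood of $\partial N$.

\smallskip
Theorem \ref{thm:GL} provides a Lagrangian immersion $N\to V$ which agrees with the inclusion near $\partial N$. Together with $L\setminus\Delta$ it forms a Lagrangian immersion of a closed connected manifold, all of whose multiple points lie in a compact subset of $V$. We make them transverse double points by a perturbation in $V$, and we apply proposition \ref{prop:resolve} with balls contained in $V$. The resulting submanifold $L'$ does not meet $K$ inside $U$.

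Finally, suppose that $x$ and $y$ have opposite signs. Then the two components of $\Delta$ are oriented as the two ends of the boundary of $[-1,1]\times\{|w|\leq2\}$, up to a common sign. Hence the orientation of $L\setminus\Delta$ extends over $N$, and the oriented case of proposition \ref{prop:resolve} applies.
\end{proof}

\subsection{Proof of theorem \ref{thm:self}}
A modification of $L$ also changes $\phi(L)$. We therefore choose $\phi$ so that it moves the region of the modification away from itself and away from $L$.

\medskip
\noindent\textbf{The choice of $\phi$.}\quad
Let $B=D\times\{|p|<\delta\}$ as in remark \ref{rmk:degree}. As $L$ is connected, there is a Morse function $f$ on $L$ all of whose critical points lie in $D$. Choose a vector field on $L$ which does not vanish at these points, and let $\psi$ be its flow at a small time $\tau>0$. For small $\tau$,
\begin{equation}\label{eq:generic}
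\psi(\mathrm{Crit}f)\cap\mathrm{Crit}f=\emptyset\qquad\text{and}\qquad f+f\circ\psi^{-1}\ \text{ is a Morse function.}
\end{equation}
The second statement holds because this function is $C^2$-close to $2f$.

The cotangent lift of $\psi$ and the fiberwise translation by $t\,df$ are Hamiltonian. We cut off their Hamiltonian functions in the region $\delta/2\leq|p|<\delta$. Let $\phi$ be the first of these maps followed by the second. For small $\tau$ and $t>0$ its Hofer norm is less than $\epsilon$, and
\[
\phi(L)=\mathrm{graph}\,(t\,df),\qquad \phi^2(L)=\mathrm{graph}\,\big(t\,d(f+f\circ\psi^{-1})\big).
\]
By \eqref{eq:generic}, $L$ is transverse to $\phi(L)$ and to $\phi^2(L)$, and $L\cap\phi(L)\cap\phi^2(L)=\emptyset$. Consequently
\[
Z=\phi(L)\cap\big(\phi^{-1}(L)\cup\phi^2(L)\big)=\phi^{-1}\big(L\cap\phi^2(L)\big)\cup\phi\big(L\cap\phi(L)\big)
\]
is a finite set. It is disjoint from $L$, because the triple intersection $\phi^{-1}(L)\cap L\cap\phi(L)$ is empty as well.

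\medskip
\noindent\textbf{The choice of the arcs.}\quad
The points of $L\cap\phi(L)$ are the critical points of $f$. Their number is congruent to $\chi(L)$ modulo two. In the oriented case their signs add up to $\pm\chi(L)$. In case (1) we arrange them in pairs, leaving at most one point unpaired. In case (2) we arrange them in pairs of opposite sign, leaving $|\chi(L)|$ points unpaired.

All these points lie in $\phi(L)\cap B$, which is a disk of dimension $n\geq2$. We join the two points of each pair by an embedded arc in this disk. We may assume that the arcs are pairwise disjoint and avoid $Z$ and the unpaired points. Let $\Gamma$ be their union.

Since $\Gamma\subset\phi(L)\setminus Z$, the set $\Gamma$ is disjoint from $\phi^{-1}(L)$ and from $\phi^2(L)$. The latter contains $\phi(\Gamma)$. Hence $\Gamma$ has an open neighborhood $U\subset B$ whose closure contains no unpaired point and satisfies
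\begin{equation}\label{eq:U}
L\cap\phi(\overline U)=\emptyset,\qquad \overline U\cap\phi(\overline U)=\emptyset .
\end{equation}

\medskip
\noindent\textbf{The modification.}\quad
Apply proposition \ref{prop:tube} with $K=\phi(L)$ to each arc, using disjoint neighborhoods contained in $U$. We obtain a connected modification $L'$ of $L$ in $U$, oriented in case (2), such that $L'\cap\phi(L)$ is the set of unpaired points.

We have $L'\subset L\cup U$. By \eqref{eq:U}, $L'$ is therefore disjoint from $\phi(\overline U)$. Outside $\phi(\overline U)$ the submanifolds $\phi(L')$ and $\phi(L)$ coincide. Thus
\[
L'\cap\phi(L')=L'\cap\phi(L)
\]
is the set of unpaired points. Near each of them $L'=L$ and $\phi(L')=\phi(L)$, so the intersection is transverse. \qed

\subsection{Proof of theorem \ref{thm:pair}}
We need to bring the arcs into $B$ first.

\begin{Lemma}\label{lem:arcs}
Let $n\geq3$, and let $L$ and $B$ be as in theorem \ref{thm:pair}. Let $\gamma_1,\dots,\gamma_k$ be disjoint embedded arcs in $M$ which meet $L$ exactly in their endpoints and are not tangent to $L$ there. Then there is a Hamiltonian diffeomorphism $\theta$ with $\theta(L)=L$ and $\theta(\gamma_i)\subset B$ for all $i$.
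\end{Lemma}

\begin{proof}
Call a system of arcs as in the statement \emph{admissible}. The manifold $M\setminus L$ is connected. After a Hamiltonian diffeomorphism supported in $M\setminus L$, we may thus assume that a short middle piece $\alpha_i$ of $\gamma_i$ lies in $B$.

\smallskip
\noindent\textit{A smooth isotopy.}
The set $\pi_1(M,L)$ is trivial. Hence the two parts of $\gamma_i\setminus\alpha_i$ can be homotoped into $B$, keeping $\alpha_i$ fixed and letting the endpoints slide in $L$. We choose the final position to be admissible and put the homotopy in general position. The trace of the arcs has dimension two, and $2+n<2n$. So the interiors of the arcs stay disjoint from $L$. As $2n\geq6$, the arcs stay embedded and pairwise disjoint. As $n\geq2$, their endpoints stay distinct and the arcs do not become tangent to $L$ there. We obtain an isotopy $\gamma_i^t$ of admissible systems which ends in $B$ and is stationary on the $\alpha_i$.

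\smallskip
\noindent\textit{Cancelling the flux.}
Let $a_i(t)$ be the symplectic area swept out by $\gamma_i$ up to time $t$. Around the midpoint of $\alpha_i$ choose a small Darboux chart in $B\setminus L$ which the moving parts of the arcs never enter. We take coordinates $(z_1,\dots,z_n)$ in which $\alpha_i$ is the real axis of $z_n$. Let $\kappa$ be a bump function on this axis. We replace $\alpha_i$ by the curve
\[
s\longmapsto\big(r_1\kappa(s)e^{\mathrm{i}Ns},\ r_2\kappa(s)e^{-\mathrm{i}Ns},\ 0,\dots,0,\ s\big).
\]
Passing from $r_1=r_2=0$ to this curve sweeps out the area $\pm cN(r_1^2-r_2^2)$, where $c=\frac12\int\kappa^2\,ds$.

We first increase $r_1=r_2$ from $0$ to a small value $r$. Then we run the isotopy $\gamma^t_i$, and at the same time we vary $r_1$ so that the area swept out in the chart is $-a_i(t)$. For large $N$ this is possible with $r_1$ staying close to $r$. The result is an isotopy of admissible systems, ending in $B$, in which every arc sweeps out zero area at all times. We denote it by $\gamma_i^t$ again.

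\smallskip
\noindent\textit{Extension.}
Let $v_t=\partial_t\gamma_i^t$. We look for functions $H_t$ which vanish on $L$ and whose Hamiltonian vector field equals $v_t$ along the arcs. The second requirement prescribes $dH_t$ along each arc. Integrating it from one endpoint determines $H_t$ on the arc. This function vanishes at the other endpoint as well, since no area is swept out. At the endpoints $v_t$ is tangent to $L$, so the prescribed differential vanishes on $TL$ there.

These are the only compatibility conditions, because near an endpoint $L$ and the arc are coordinate subspaces meeting in a point. Hence such functions $H_t$ exist. Their flow preserves $L$ and moves the arcs as required.
\end{proof}

We now prove theorem \ref{thm:pair}. Replacing $K$ by a Hamiltonian image, we may assume that it is transverse to $L$. Arrange the intersection points in pairs, leaving at most one unpaired in case (1). In case (2) use pairs of opposite sign, leaving $|[L]\cdot[K]|$ points unpaired. Join the points of each pair by disjoint embedded arcs in $K$ which avoid the other intersection points.

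Let $\theta$ be as in lemma \ref{lem:arcs}. The images of the arcs lie in $\theta(K)\cap B$. We apply proposition \ref{prop:tube} to $L$, $\theta(K)$ and each of these arcs, with disjoint neighborhoods contained in $B$. The resulting modification $L'$ and the map $\phi=\theta^{-1}$ have the required properties. \qed

\subsection{Proof of theorem \ref{thm:rigid}}
We use the moduli spaces of Gromov \cite{Gr1} in the form given by Oh \cite{Oh}. As in \cite{Al}, an index count controls the bubbling. For the standard facts on transversality and compactness we refer to \cite{MS}.

Treating the components separately, we may assume that $L$ is connected. By Gromov compactness, the hypothesis on $J$ persists if we perturb $J$ slightly and enlarge the area bound to $\|H\|+\eta$ for a small $\eta>0$. So we may assume that $J$ is regular for simple spheres and for chains of distinct simple spheres.

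\medskip
\noindent\textbf{The moduli spaces.}\quad
Let $\beta_R:\R\to[0,1]$, $R\geq0$, be a smooth family of compactly supported functions. We require that $\beta_R$ is non-decreasing on $(-\infty,0]$ and non-increasing on $[0,\infty)$, that $\beta_0=0$, and that $\beta_R=1$ on $[-R,R]$ for $R\geq1$. Consider pairs $(R,u)$, where $u:\R\times[0,1]\to M$ has finite energy, has boundary on $L$ and solves
\[
\partial_su+J(u)\big(\partial_tu-\beta_R(s)X_H(t,u)\big)=0 .
\]
Such a map extends to a disk and so has a class $A\in\HH_2(M,L;\Z)$. Its energy is at most $\om(A)+\|H\|$. Since $H$ displaces $L$, there is no solution with $\om(A)\leq0$ for large $R$.

We add a small generic Hamiltonian perturbation to the equation, depending on $R$ and on the point of the strip. It is supported in a compact subset of the strip and in a compact range of positive $R$. Then the energy is at most $\om(A)+\|H\|+\eta$. For $\om(A)\leq0$, the space $\M(A)$ of solutions in the class $A$ is a manifold of dimension $n+\mu(A)+1$. At $R=0$ the only such solutions are the constant ones, and these are regular. Thus $\partial\M(0)=L$. Let $\ev:\M(A)\to M$ be the evaluation at the interior point $z_0=(0,\frac12)$.

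\medskip
\noindent\textbf{The limit set.}\quad
Consider a sequence in $\M(0)$ without convergent subsequence. After passing to a subsequence, it converges to an element $(R,u)\in\M(A)$ together with a non-empty collection of holomorphic disks and spheres of total class $-A$. Their total area is $-\om(A)\leq\|H\|+\eta$. So the hypothesis applies to each of them, and $\mu(A)\leq-2$. Only finitely many classes $A$ occur.

If no sphere is attached at $z_0$, the limit of the values of $\ev$ lies in $\ev(\M(A))$, and $\dim\M(A)\leq n-1$.

Otherwise this limit is joined to $u(z_0)$ by a chain of $k\geq1$ distinct simple spheres. Their classes $A_1,\dots,A_k$ satisfy $2\sum c_1(A_i)\leq-\mu(A)$. The configurations consisting of $(R,u)$, such a chain, and a point on its last sphere form a manifold of dimension
\[
n+\mu(A)+1+\sum_{i=1}^k\big(2c_1(A_i)-2\big)\ \leq\ n-1 .
\]

Hence the limit set of $\ev:\M(0)\to M$ has dimension at most $n-1$, while $\dim\M(0)=n+1$. In other words, $\ev$ is a bordism of pseudocycles from $L$ to the empty set.

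\medskip
\noindent\textbf{Conclusion.}\quad
Every class in $\HH_n(M;\Z/2)$ is represented by a map from a closed manifold. In general position this map misses the limit set of $\ev$. Its fiber product with $\M(0)$ is then a compact one-manifold, so it meets $L$ in an even number of points. By Poincar\'e duality, $[L]=0$ modulo two.

If $L$ is oriented and spin, then $\M(0)$ is orientable \cite[chapter 8]{FOOO}. Oriented bordant pseudocycles define the same integral homology class \cite{Zi}. Therefore $[L]=0\in\HH_n(M;\Z)$. \qed

\section{Applications}\label{sec:appl}

\subsection{The extrinsic topology of displaceable Lagrangian submanifolds}

\begin{Thm}\label{thm:class}
Let $M$ be a connected symplectic manifold of dimension $2n\geq4$.
\begin{enumerate}
\item A class $A\in\HH_n(M;\Z/2)$ contains a displaceable Lagrangian submanifold if and only if $A\cdot A=0$ and $A$ is represented by a Lagrangian immersion of a closed manifold.
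\item For $n\geq3$, a class $A\in\HH_n(M;\Z)$ contains a displaceable oriented Lagrangian submanifold if and only if $A\cdot A=0$ and $A$ is represented by a Lagrangian immersion of a closed oriented manifold.
\end{enumerate}
In both cases the submanifold can be chosen connected and of arbitrarily small displacement energy.
\end{Thm}

\begin{proof}
The conditions are clearly necessary. Conversely, take a Lagrangian immersion in the class $A$. Move its components separately by Hamiltonian isotopies so that the image becomes connected and has only transverse double points. Proposition \ref{prop:resolve} gives a connected Lagrangian submanifold $L$ in the class $A$, oriented in case (2). By \eqref{eq:euler}, $\chi(L)$ is even in case (1) and zero in case (2). Theorem \ref{thm:self} and remark \ref{rmk:degree} finish the proof.
\end{proof}

By theorem \ref{thm:GL}, the existence of the immersion is a question of homotopy theory. In low dimensions the answer is explicit.

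\begin{Cor}
In a simply connected symplectic six-manifold, every class in $\HH_3(M;\Z)$ contains a displaceable oriented Lagrangian submanifold.
\end{Cor}

\begin{proof}
The Hurewicz map $\pi_3(M)\to\HH_3(M;\Z)$ is onto. Every map $S^3\to M$ satisfies the hypotheses of theorem \ref{thm:GL}, because $\HH^2(S^3;\R)=0$ and all complex vector bundles over $S^3$ are trivial. The intersection form is skew-symmetric, so $A\cdot A=0$.
\end{proof}

\begin{Cor}
Let $M$ be a closed connected symplectic four-manifold.
\begin{enumerate}
\item A class $A\in\HH_2(M;\Z/2)$ contains a displaceable Lagrangian surface if and only if $A\cdot A=0$.
\item A class $A\in\HH_2(M;\Z)$ contains a displaceable oriented Lagrangian surface if and only if $A=0$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) Represent $A$ by a map $g:N\to M$ from a closed connected non-orientable surface. Adding a cross-cap if necessary, we arrange $\chi(N)\equiv\langle c_1(M),A\rangle$ modulo two. We have $\HH^2(N;\R)=0$. Complex vector bundles of rank two over $N$ are classified by $c_1\in\HH^2(N;\Z)=\Z/2$. The class $c_1(TN\otimes\C)$ reduces to $w_1(N)^2$, which evaluates to $\chi(N)$ modulo two. So $TN\otimes\C\cong g^*TM$, and $A$ is represented by a Lagrangian immersion. Now apply theorem \ref{thm:class}.

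(2) A small Lagrangian torus in a Darboux chart is displaceable and null-homologous. Conversely, let $L$ be oriented and displaceable, and let $J$ be generic. The moduli spaces of simple disks and of simple spheres have dimensions $\mu-1$ and $2c_1-2$. Since $\mu$ is even, simple disks have $\mu\geq2$ and simple spheres have $c_1\geq1$. By Lazzarini's theorem \cite{La}, the class of a non-constant holomorphic disk is a positive integral combination of classes of simple disks and spheres. Hence the hypothesis of theorem \ref{thm:rigid} holds. Oriented surfaces are spin, so $[L]=0$.
\end{proof}

Albers' theorem also concerns homology in degrees below $n$. By remark \ref{rmk:degree}, no vanishing statement survives in these degrees either.

\begin{Ex}
(1) For odd $k$, the anti-diagonal in $\CP^k\times\CP^k$ has even Euler characteristic $k+1$. It therefore has a displaceable modification $L'$ in an arbitrarily small ball. The map
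\[
\HH_j(L';\Z/2)\longrightarrow\HH_j(\CP^k\times\CP^k;\Z/2)
\]
is non-zero for every even $j\leq2k$. By theorem \ref{thm:rigid}, $L'$ bounds a non-constant holomorphic disk of Maslov index at most one for every compatible almost complex structure.

(2) Let $Q$ be a closed connected oriented manifold of dimension at least three with $\chi(Q)=0$. Then $T^*Q$ contains a displaceable oriented Lagrangian submanifold $L'$ for which $\HH_*(L';\Z)\to\HH_*(T^*Q;\Z)$ is onto.
\end{Ex}

\subsection{Lagrangian intersections and width}
Theorem \ref{thm:pair} applies in particular when $K$ is Lagrangian.

\begin{Cor}
Let $L,K$ be connected Lagrangian submanifolds of a simply connected symplectic manifold of dimension at least six, and assume that their intersection number is even. After a modification of $L$ in an arbitrarily small ball, with $K$ left unchanged, they can be separated by a Hamiltonian diffeomorphism. \qed
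\end{Cor}

A Lagrangian submanifold $L$ is \emph{stably displaceable} if the product of $L$ and the zero section is displaceable in $M\times T^*S^1$. Stably displaceable sets are not heavy \cite{EP}. For this weaker form of displacement the Euler characteristic plays no role.

\begin{Prop}
Let $L$ be a connected Lagrangian submanifold and $B$ an open neighborhood of one of its points. Then $L$ has a stably displaceable modification in $B$. It can be chosen oriented if $L$ is oriented and $n\geq3$.
\end{Prop}

\begin{proof}
We use the following theorem of Laudenbach and Sikorav \cite{LS}. Suppose that a closed connected submanifold of middle dimension is not Lagrangian and that its normal bundle has a nowhere vanishing section. Then some Hamiltonian vector field is nowhere tangent to it, and so it is displaceable.

Let $B=D\times\{|p|<\delta\}$. Let $\alpha$ be a small non-closed one-form supported in the interior of a closed disk $N\subset D$, and let $S\subset M$ be its graph over $L$. The theorem just quoted applies to $S\times S^1\subset M\times T^*S^1$. Hence $V\times S^1$ is displaceable for some open neighborhood $V$ of $S$.

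The map $\alpha:N\to V\cap B$ pulls $\om$ back to $\pm d\alpha$. In $M$ it is homotopic, relative to a neighborhood of $\partial N$, to the Lagrangian inclusion of $N$. So it satisfies the hypotheses of theorem \ref{thm:GL}. We replace it by a Lagrangian immersion into $V\cap B$ and apply proposition \ref{prop:resolve}. The result is a modification of $L$ in $B$ which is contained in $V$.
\end{proof}

The \emph{width} $w(L)$ is the supremum of $\pi r^2$ over all symplectic embeddings of the ball of radius $r$ into $M$ under which the preimage of $L$ is the real part of the ball. A conjecture of Barraud and Cornea \cite{BC} implies $w(L)\leq2e(L)$. Charette \cite{Ch} proved this inequality for orientable surfaces. Dimitroglou Rizell \cite{DR} found counterexamples in $\C^n$ for $n\geq3$. We obtain counterexamples in dimension four as well.

\begin{Cor}
In every symplectic manifold of dimension at least four there are Lagrangian submanifolds $L_j$ with $\inf_j w(L_j)>0$ and $e(L_j)\to0$. In dimension at least six they can be chosen orientable.
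\end{Cor}

\begin{proof}
Take a Lagrangian torus $L$ and an embedded closed ball whose real part is its intersection with $L$. Apply theorem \ref{thm:self} with $\epsilon=1/j$ and with $B$ disjoint from this ball.
\end{proof}

\begin{Rmk}
Our method has two limitations. It gives no control over the number of handles added to $L$, and it does not preserve the vanishing of the Maslov class. We therefore do not decide which classes contain displaceable Lagrangian submanifolds of a prescribed diffeomorphism type or of Maslov class zero. Some change of topology is unavoidable in general: a relatively spin rational homology sphere with $[L]\neq0\in\HH_n(M;\Q)$ is non-displaceable by the theorem of \cite{FOOO} quoted in the introduction.
\end{Rmk}

\end{document}
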